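# The exponent of exponential convergence on polytopes is 1/d

Claude

*Autonomous unpublished manuscript*

**Abstract.** For elliptic problems with analytic data, $hp$-finite elements with $N$ degrees of freedom converge like $\exp(-bN^{1/3})$ on polygons and $\exp(-bN^{1/5})$ on polyhedra. We construct explicit conforming elements that raise these exponents to $1/2$ and $1/3$, up to a logarithm. On a Lipschitz polytope in $\mathbb R^d$ the error is at most $C\exp(-bN^{1/d}(\log N)^{-(d-1)/d})$. This holds for all coercive second-order systems with piecewise analytic data and mixed boundary conditions, and the spaces do not depend on the operator. The exponent $1/d$ is optimal, and for $d=2$ so is the logarithm. We also prove that piecewise polynomials cannot beat the exponents $1/3$ and $1/5$ on any mesh of convex cells.

## 1. Introduction

### 1.1 Previous results

Finite element errors for problems with analytic data can decay like $\exp(-bN^\gamma)$. If the solution is analytic on each closed element, then $\gamma=1/d$. In that case Dong [8] improved the constant $b$ by using total-degree and serendipity bases, and asked what happens under general $hp$-refinement. On polytopes, solutions have corner and edge singularities, and the main loss is in $\gamma$ itself. The best known finite element rates are the following.

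* **Polygons:** $\gamma=1/3$, by Guo and Babuška [3, 13].
* **Polyhedra:** $\gamma=1/5$. This was announced by Babuška and Guo [4]. It was proved for classes of polyhedra by Schötzau, Schwab and Wihler [22] and by Schötzau and Schwab [21], using the regularity theory of Costabel, Dauge and Nicaise [6].

Faster methods exist for special planar problems. For harmonic functions, $\gamma=1/2$ is reached by harmonic polynomials on graded meshes [15] and by rational functions [11]. Nakatsukasa and Trefethen [20] obtain $\exp(-bN/\log N)$ for holomorphic functions of one variable that continue along spirals around their branch points. Li and Zhang [17] observe $\gamma=1/2$ numerically with bases built from known singular exponents.

In general, $\gamma=1/d$ is attained non-constructively by the span of the exact solutions for polynomial data (cf. Melenk [18]). We show that explicit finite elements attain it up to a logarithm.

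### 1.2 Setting

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz domain with a fixed conforming simplicial triangulation $\mathcal T$. A *face* is a closed simplex of $\mathcal T$ of any dimension $0,\dots,d$. Let $\Gamma_D$ be a possibly empty union of boundary $(d-1)$-faces. Put
$$V=\{v\in H^1(\Omega;\mathbb C^m):v|_{\Gamma_D}=0\},\qquad Dv=(v,\nabla v).$$
Let $u\in V$ solve
$$a(u,v):=\int_\Omega A\,Du\cdot Dv=\int_\Omega f\cdot Dv=:\mathcal F(v)\qquad(v\in V),$$
where the dot product is bilinear. We call the problem *admissible* if:

* **(A1)** On each $d$-simplex $T$, both $A$ and $f$ extend holomorphically to the complex $r_0$-neighbourhood of $T$, where they are bounded by $K_0$.
* **(A2)** $\operatorname{Re}a(v,\bar v)\ge c_0\|v\|_{H^1}^2$ for all $v\in V$.

This covers diffusion and linear elasticity in composite materials. Piecewise analytic Neumann data can be absorbed into $f$ by the divergence theorem.

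Positive constants $b,c,C,M,\dots$ depend only on the geometry and on $m,r_0,K_0,c_0$. Unnumbered constants may change from line to line.

### 1.3 The spaces

Each simplex $S$ of the barycentric subdivision of $\mathcal T$ corresponds to a chain of faces $F_0\subset\dots\subset F_d=T$ with $\dim F_k=k$. Its vertices are the barycentres $g_k$ of the $F_k$. Parametrize $S$ by the Duffy map [9]
$$\Phi_S(\xi)=g_0+\sum_{k=1}^dy_k(g_k-g_{k-1}),\qquad y_k=\xi_1\cdots\xi_k,\qquad \xi\in[0,1]^d .$$
Set $y_0=1$ and $y_{d+1}=0$. The barycentric coordinate of $g_k$ is $y_k-y_{k+1}$, so each $y_k$ is a well-defined continuous piecewise affine function on $\overline\Omega$. For $d=3$, $\xi_1$ measures the distance to a vertex, $\xi_2$ the angle to an edge, and $\xi_3$ the angle around that edge. We write $t_k=-\log\xi_k$.

Let $W_{J,p}$ consist of the continuous functions of $\xi\in[0,1]$ that, in the variable $t=-\log\xi$, are polynomials of degree at most $p$ on each of
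$$[0,1],\ [1,2],\ [2,4],\ \dots,\ [2^{J-1},2^J],$$
and are constant for $t\ge2^J$. Let $\mathcal P_p$ be the polynomials of degree at most $p$ in $\xi_d$. Define
$$X_{J,p}=\bigl\{v\in C(\overline\Omega;\mathbb C^m):\ v|_{\Gamma_D}=0,\ \ v\circ\Phi_S\in (W_{J,p}^{\otimes(d-1)}\otimes\mathcal P_p)^m\ \text{ for all }S\bigr\}.$$
These spaces increase with $J$ and $p$. For $p\ge2$ put $V_p=X_{\lceil\log_2p\rceil,p}$.

Thus $V_p$ uses $O((\log p)^{d-1})$ mapped tensor-product elements of degree $p$, graded doubly exponentially. Its dimension satisfies
$$N=\dim V_p\le Cp^d(\log p)^{d-1}.\tag{1}$$

### 1.4 New results

**Theorem 1.** We have $V_p\subset V$. For every admissible problem, the Galerkin solution $u_p\in V_p$ satisfies
$$\|u-u_p\|_{H^1(\Omega)}\le Ce^{-cp}\le C\exp\Bigl(-b\,\frac{N^{1/d}}{(\log N)^{(d-1)/d}}\Bigr).$$

In three dimensions, accuracy $e^{-L}$ therefore needs $O(L^3\log^2L)$ unknowns, compared with $O(L^5)$ for $hp$-FEM. The theorem rests on a new regularity property.

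**Theorem 2.** There is $\kappa>0$ with the following property. Fix $S$, an index $k$, and $\xi_j\in(0,1]$ for $j\ne k$. Put $\delta=\prod_{j\ne k}\xi_j$. For every $s\ge0$, the function $t\mapsto u\circ\Phi_S|_{\xi_k=e^{-t}}$ extends holomorphically to the disc
$$|t-s|<\kappa(1+s),$$
and is bounded there by $C(\delta e^{-s})^{-d/2}$.

Classical weighted analytic regularity [3, 6] corresponds to discs of fixed radius, that is, to a strip in $t$. Theorem 2 gives a sector.

**Theorem 3.**

(a) For every admissible $A$ and every $N$-dimensional space $X\subset H^1$, there is an admissible $f$ with $\operatorname{dist}_{H^1}(u,X)\ge c\exp(-CN^{1/d})$.

(b) Let $\Omega=\{x,y>0,\ x+y<1\}$, let $\Gamma_D$ consist of its two legs, and let $m=1$. For suitable fixed $r_0,K_0,c_0$ and every space $X\subset H^1$ of dimension $N\ge2$, there is an admissible problem with constant $A$ such that
$$\operatorname{dist}_{H^1}(u,X)\ge c\exp\bigl(-C(N/\log N)^{1/2}\bigr).$$

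Part (a) is a standard width argument. Part (b) shows that, for $d=2$, Theorem 1 has the optimal order among operator-independent spaces, including the logarithm.

**Theorem 4.** Let $d\in\{2,3\}$ and $\Omega=(-1,1)^d\setminus[0,1)^d$, the L-shaped or Fichera domain. Let $u\in H^1_0(\Omega)$ solve $-\Delta u=1$. Partition $\Omega$ into finitely many convex cells $K$. Let $v|_K$ be a polynomial of total degree at most $p_K$, and put $N=\sum_K(p_K+1)^d$. Then
$$\|u-v\|_{L^2(\Omega)}\ge c\exp\bigl(-CN^{1/(2d-1)}\bigr),$$
with absolute constants.

No continuity or shape regularity is assumed. So on affine elements, the choice among tensor-product, total-degree and serendipity bases can affect $b$ but cannot improve $\gamma$. One-dimensional lower bounds of this kind are due to Gui and Babuška [12].

**Credit and scope.** Singular element maps go back to Babuška and Oh [5]. The variable $\log r$ is used on ordinary geometric meshes in [10]. The benefit of sectorial analyticity in one variable underlies [20] and double-exponential quadrature [23]. Proving analyticity by inserting a parameter into a change of variables is the idea of complex scaling [1] and of Angenent's parameter trick [2].

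Our results are asymptotic and count degrees of freedom. We make no claim about conditioning or about the accuracy at which $V_p$ overtakes $hp$-FEM. We do not prove that the logarithm is necessary for $d\ge3$.

## 2. Tools

We use three known results. Let $V^q$ be the analogue of $V$ in $W^{1,q}$.

**(F1)** *There is $q\in(2,3)$ such that $a$ induces an isomorphism $V^q\to(V^{q'})^*$.*

This follows from interpolation of the spaces $V^q$ and Šneiberg's theorem [14, §§3, 6]. The exponent and the bound for the inverse can be chosen uniformly over admissible $A$. Indeed, these $A$ form a compact subset of $L^\infty$, and invertibility is stable under perturbation and passes to exponents in $[2,q]$ by interpolation.

**(F2)** *Consider a linear second-order system on the unit ball that satisfies a uniform Legendre–Hadamard condition, with fixed bounds on each derivative of its coefficients and data. Its weak solutions satisfy $\|w\|_{C^2(B_{1/2})}\le C(\|w\|_{L^2(B_1)}+1)$. If the coefficients and data are analytic, so is $w$* [19, Ch. 6].

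Assumption (A2) implies the Legendre–Hadamard condition for $A$. Hence $u$ is analytic inside each $T$.

**(F3)** (Cauchy–Kovalevskaya [16, §9.4].) *Consider a linear second-order system, solved for the second normal derivative to a hyperplane through $0$, with holomorphic coefficients of fixed bound on the complex unit ball. If the right side and Cauchy data are holomorphic and bounded by $H$ there, then there is a unique holomorphic solution on a ball of fixed radius, bounded by $CH$.*

We also use Hardy's inequality
$$\|v/\operatorname{dist}(\cdot,Y)\|_{L^r(\Omega)}\le C\|v\|_{W^{1,r}(\Omega)}$$
for affine subspaces $Y$ of codimension greater than $r$.

**Lemma 5.** There is $c_1>0$ such that, for $x\in S$ and $0\le k\le d$, every face at distance less than $c_1y_k(x)$ from $x$ contains $F_k$. In particular, $\operatorname{dist}(x,\partial T)\ge c_1y_d(x)$.

*Proof.* Let $\varphi$ be the hat function on $\mathcal T$ of a vertex of $F_k$. Then $\varphi(g_j)=1/(j+1)$ for $j\ge k$, so $\varphi(x)\ge y_k(x)/(d+1)$. The function $\varphi$ is Lipschitz and vanishes on every face that omits this vertex. ∎

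We will twice use the following observation.

**(G)** *A line cannot leave a face $H$ at a point $x$ if it is parallel to the smallest face $H'$ containing $x$.*

This holds because $x$ lies in the relative interior of $H'\subset H$.

## 3. Proof of Theorem 2

Each coordinate line of $\Phi_S$ is a ray from a point of $F_{k-1}$. Along this ray the triangulation looks like a cone with apex at that point. This lets us treat all singularities by one radial deformation.

**Step 1: the deformation.** Translate so that $\Phi_S|_{\xi_k=0}=0\in F_{k-1}$, and put $x_*=\Phi_S|_{\xi_k=1}$. The function in question is $u(e^{-t}x_*)$. On the segment $[0,x_*]$, the value $y_{k-1}$ is constant, and $|x_*|\le Cy_{k-1}$.

Let $E$ be the open ellipsoid with centre $x_*/2$, semi-axis $(\frac12+\eta)|x_*|$ along $x_*$, and remaining semi-axes $\eta|x_*|$. By Lemma 5, for a small fixed $\eta>0$, every face meeting $\overline E$ contains $0$. By (G), a face containing a point $x\in E\setminus\{0\}$ then contains the whole intersection of $E$ with the ray from $0$ through $x$.

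Let $\rho$ be the positively $1$-homogeneous function with $E=\{\rho<1\}$. The shape of $E$ is fixed, so
$$c\frac{|x|}{|x_*|}\le\rho(x)\le C\frac{|x|}{|x_*|},\qquad|\partial^\beta\rho|\le C_\beta\,\rho\,|x|^{-|\beta|},\qquad\rho(x_*)=e^{-s_0},\tag{2}$$
where $s_0=\log(1+\eta)$. Define
$$\Psi_\zeta(x)=\rho(x)^\zeta x\quad(x\in E),\qquad\Psi_\zeta(x)=x\quad(x\notin E).$$
For real $\zeta>-1$ this is a homeomorphism that maps every face onto itself. It is locally bi-Lipschitz away from $0$.

By Euler's identity, $P=\nabla\rho\,x^{\mathsf T}/\rho$ is a projection, and it is bounded by (2). On $E$ we have $(\Psi_\zeta')^{\mathsf T}=\rho^\zeta(I+\zeta P)$. Therefore
$$\det\Psi_\zeta'=(1+\zeta)\rho^{d\zeta},\qquad(\Psi_\zeta')^{-\mathsf T}=\rho^{-\zeta}G_\zeta,\qquad G_\zeta=I-\tfrac{\zeta}{1+\zeta}P.\tag{3}$$

**Step 2: a holomorphic family of problems.** Let $\zeta\in\mathbb C$ with $|\zeta|\le\frac12$. For $x\in E$ and $\tau=-\log\rho(x)$,
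$$|\Psi_\zeta(x)-x|\le Ce^{-\tau}|\zeta|\tau e^{|\zeta|\tau}\le C|\zeta|.$$
So for $|\zeta|$ below a fixed bound, $A(\Psi_\zeta(x))$ and $f(\Psi_\zeta(x))$ are defined by the extensions from the simplex containing $x$. On $E\cap\Omega$ put
$$D_\zeta w=(\rho^\zeta w,\ G_\zeta\nabla w),\qquad\tilde D_\zeta v=\Bigl(\rho^\zeta v,\ G_\zeta\bigl(\nabla v-(d-2)\zeta\,v\,\nabla\rho/\rho\bigr)\Bigr),$$
with $G_\zeta$ acting on the gradient of each component. Define
$$a_\zeta(w,v)=(1+\zeta)\int_{\Omega\cap E}A(\Psi_\zeta)\,D_\zeta w\cdot\tilde D_\zeta v+\int_{\Omega\setminus E}A\,Dw\cdot Dv,$$
$$\mathcal F_\zeta(v)=(1+\zeta)\int_{\Omega\cap E}\rho^\zeta f(\Psi_\zeta)\cdot\tilde D_\zeta v+\int_{\Omega\setminus E}f\cdot Dv .$$

These forms are uniformly bounded on $V$, for the following reasons.

* By (2), $|\rho^\zeta|\le C|x|^{-1/2}$ on $E$. Multiplication by $|x|^{-1/2}$ is bounded from $H^1$ to $L^2$ for every $d\ge2$.
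* By (2), $|\nabla\rho|/\rho\le C/|x|$. The term containing this factor is controlled by Hardy's inequality if $d\ge3$, and is absent if $d=2$.

The forms depend holomorphically on $\zeta$, and $a_0=a$. Schwarz's lemma gives $\|a_\zeta-a\|\le C|\zeta|$. By (A2) and a Neumann series, there is a fixed $\varepsilon>0$ such that, for $|\zeta|<\varepsilon$, the problem
$$a_\zeta(w_\zeta,v)=\mathcal F_\zeta(v)\qquad(v\in V)\tag{4}$$
has a unique solution $w_\zeta\in V$. It is holomorphic in $\zeta$, and $\|w_\zeta\|_{H^1}\le C$.

**Step 3: identification for $-\varepsilon<\zeta\le0$.** Put $w=u\circ\Psi_\zeta$. Given $v\in V$, define $\tilde v$ by $\tilde v\circ\Psi_\zeta=\rho^{-(d-2)\zeta}v$ in $E$ and $\tilde v=v$ outside $E$. Both $w$ and $\tilde v$ are locally $H^1$ away from $0$ and vanish on $\Gamma_D$. By (3), in $E\cap\Omega$,
$$(Du)\circ\Psi_\zeta=\rho^{-\zeta}D_\zeta w,\qquad(D\tilde v)\circ\Psi_\zeta=\rho^{-(d-1)\zeta}\tilde D_\zeta v.\tag{5}$$
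Hence, with all integrals over $E\cap\Omega$,
$$\int|Du|^2=(1+\zeta)\int\rho^{(d-2)\zeta}|D_\zeta w|^2,\qquad\int|D\tilde v|^2=(1+\zeta)\int\rho^{-(d-2)\zeta}|\tilde D_\zeta v|^2 .$$
Since $\rho^\zeta\ge1$, both $Dw$ and $D\tilde v$ belong to $L^2$. A point is removable for $H^1$ when $d\ge2$, so $w,\tilde v\in V$.

By (3) and (5), the identity $a(u,\tilde v)=\mathcal F(\tilde v)$ reads $a_\zeta(w,v)=\mathcal F_\zeta(v)$. Thus
$$w_\zeta=u\circ\Psi_\zeta\qquad(-\varepsilon<\zeta\le0).\tag{6}$$

**Step 4: point values.** Let $x_s=e^{-s}x_*$, so that $y_d(x_s)=\delta e^{-s}$. Put $r=c\delta e^{-s}$ with $c$ small. By Lemma 5 and $0\in\partial T$, we have $r\le|x_s|/2$ and $B(x_s,r)\subset T\cap E$.

Rescale this ball to the unit ball. The coefficients and data of (4) become sums of products of
$$A(\Psi_\zeta),\quad f(\Psi_\zeta),\quad G_\zeta,\quad r\rho^\zeta,\quad r\nabla\rho/\rho .$$
By (2), each derivative of these in the rescaled variable is uniformly bounded. The principal coefficients differ from those of $A$ by $O(|\zeta|)$. After decreasing $\varepsilon$, (F2) therefore gives
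$$|w_\zeta(x_s)|\le Cr^{-d/2}\qquad(|\zeta|<\varepsilon).$$
By the gradient bound in (F2), $w_\zeta(x_s)$ is a limit of averages of $w_\zeta$ over shrinking balls, uniformly in $\zeta$. So it is holomorphic in $\zeta$.

By (6), for $-\varepsilon<\zeta\le0$,
$$w_\zeta(x_s)=u(e^{-t}x_*),\qquad t=s+\zeta(s+s_0).$$
Since $u$ is analytic inside $T$, the identity persists for $0<\zeta<\varepsilon$. This proves Theorem 2 with $\kappa=\varepsilon\min(1,s_0)$. ∎

## 4. Faces of codimension one and two

**Lemma 6.** Let $\alpha=1-2/q$.

(a) The solution $u$ is continuous on $\{y_{d-2}>0\}\subset\overline\Omega$ and vanishes on $\Gamma_D$ there. For $0<\delta\le1$, its $C^\alpha$ norm on $S\cap\{y_{d-2}\ge\delta\}$ is at most $C\delta^{-M}$.

(b) For fixed $\xi_1,\dots,\xi_{d-1}>0$, the function $\xi_d\mapsto u\circ\Phi_S$ extends holomorphically to a fixed neighbourhood of $[0,1]$. It is bounded there by $Cy_{d-1}^{-M}$.

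*Proof.* Let $j\in\{d-2,d-1\}$, $x\in S$ and $0<\delta\le y_j(x)$. Let $Z$ be the linear space parallel to $F_j$. Choose a smooth cutoff $\chi$ supported in $B(x,c_1\delta/2)$, equal to $1$ on $B=B(x,c_1\delta/4)$, with $|\nabla\chi|\le C/\delta$.

For $z\in Z$ with $|z|<c\delta$, the map $\Theta_z=\mathrm{id}+\chi z$ is a diffeomorphism. It preserves every face, by Lemma 5 and (G). Pull the problem back by $\Theta_z$. The new coefficients and data extend holomorphically to $z\in Z\otimes\mathbb C$, $|z|<c\delta$, and differ from $A,f$ by $O(|z|/\delta)$ in $L^\infty$.

By (F1) and a Neumann series, the solutions $w_z\in V^q$ are holomorphic and uniformly bounded for $|z|<c_2\delta$. For real $z$ they equal $u(\cdot+z)$ on $B\cap\Omega$.

(a) Take $j=d-2$. Cauchy's estimates bound the derivatives along $Z$:
$$\|\partial_Z^\beta u\|_{W^{1,q}(B\cap\Omega)}\le C_\beta\delta^{-|\beta|}.$$
Inside $B$, the simplex $T$ coincides with the product of $Z$ and a plane sector. Hence there is a product $Q_1\times Q_2$ with $T\cap B(x,c\delta)\subset Q_1\times Q_2\subset T\cap B$. Here $Q_1$ is a ball in $Z$ and $Q_2$ is a plane convex set, with diameters and inradii comparable to $\delta$. For $d=2$ the factor $Q_1$ is absent.

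Sobolev embedding in the $Z$ variables bounds $u$ in $C^1(Q_1;W^{1,q}(Q_2))$ by $C\delta^{-M}$. Morrey's embedding $W^{1,q}(Q_2)\subset C^\alpha(Q_2)$ then bounds $u$ in $C^\alpha(T\cap B(x,c\delta))$ by $C\delta^{-M}$. Pairs of points farther apart than $c\delta$ are handled by the supremum bound.

The traces of $u$ agree on common $(d-1)$-faces and vanish on $\Gamma_D$. Since $\Omega$ is Lipschitz, the $d$-simplices containing a given point are connected through such common faces. Continuity follows.

(b) Take $j=d-1$ and $\delta=y_{d-1}(x)$. Put $x'=x+\theta\delta(g_d-x)$ with $\theta>0$ small. Then $y_d(x')\ge\theta\delta$.

On $B\cap T$, the function $w_z$ solves the system with coefficients $A(\cdot+z)$ and data $f(\cdot+z)$. As in Step 4 above, (F2) shows that $Dw_z(x')$ is holomorphic for $|z|<c\delta$ and bounded by $C(\theta\delta)^{-d/2-1}$. Here $c$ is independent of $\theta$. For real $z$, these values are the Cauchy data of $u$ on the hyperplane $x'+Z$.

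By the Legendre–Hadamard condition, this hyperplane is uniformly noncharacteristic. After rescaling by a multiple of $\delta$, (F3) gives a holomorphic solution on the complex ball of radius $c_3\delta$ about $x'$, with $c_3$ independent of $\theta$. By interior analyticity and uniqueness, it extends $u|_T$.

Fix $\theta$ so small that $|x-x'|\le c_3\delta/2$. Then $u|_T$ extends to the complex ball of radius $c_3\delta/2$ about $x$, with bound $C\delta^{-M}$. Since $\partial\Phi_S/\partial\xi_d=y_{d-1}(g_d-g_{d-1})$, claim (b) follows. ∎

## 5. Proof of Theorem 1

Write $\hat v=v\circ\Phi_S$ and $R=2^J$, with $J\ge1$.

### 5.1 Conformity and an inverse estimate

**Lemma 7.** We have $X_{J,p}\subset V$, and $\|v\|_{H^1}\le Cp^2R^{d/2}\|v\|_{L^\infty}$ for $v\in X_{J,p}$.

*Proof.* Since $t_k=\log(y_{k-1}/y_k)$ and $\xi_d=y_d/y_{d-1}$, the chain rule gives
$$|\nabla v|\le C\Bigl(\sum_{k<d}y_k^{-1}|\partial_{t_k}\hat v|+y_{d-1}^{-1}|\partial_{\xi_d}\hat v|\Bigr).\tag{7}$$
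The volume element is $dx=C_S\,(y_1\cdots y_{d-1})\,y_{d-1}\,dt_1\cdots dt_{d-1}\,d\xi_d$.

At $\xi_j=0$, the function $\hat v$ is independent of $\xi_{j+1},\dots,\xi_d$. For $j<d$ it is also constant in $t_j$ on $[R,\infty]$. So $\partial_{t_k}\hat v$ vanishes unless $t_1,\dots,t_k\le R$, and $\partial_{\xi_d}\hat v$ vanishes unless $t_1,\dots,t_{d-1}\le R$. By (7), $v$ is Lipschitz, so $v\in V$.

Markov's inequality bounds each of these derivatives by $2p^2\|v\|_\infty$. For $k<d$,
$$y_k^{-2}(y_1\cdots y_{d-1})\,y_{d-1}\le y_{d-1}/y_k=e^{-(t_{k+1}+\dots+t_{d-1})}.$$
Integration gives $\|\nabla v\|_{L^2}^2\le Cp^4R^{d-1}\|v\|_\infty^2$. ∎

### 5.2 An interpolation operator

For $k<d$, let $I_k:C[0,1]\to W_{J,p}$ act in the variable $\xi_k$ as follows.

* On each mesh interval in $0\le t_k\le R/2$, use Chebyshev–Lobatto interpolation of degree $p$ in $t_k$.
* For $t_k\ge R$, use the value at $\xi_k=0$.
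* On $[R/2,R]$, join these affinely in $t_k$.

Let $I_d$ be Chebyshev–Lobatto interpolation in $\xi_d$, and put $I=I_1\cdots I_d$. Each $I_k$ has norm at most $Cp$ in the supremum norm. Each preserves constants and the values at $\xi_k=0$ and $\xi_k=1$.

**Lemma 8.** If $v\in C(\overline\Omega)$ vanishes on $\Gamma_D$, there is $\mathcal Iv\in X_{J,p}$ with $(\mathcal Iv)\circ\Phi_S=I(v\circ\Phi_S)$ for every $S$.

*Proof.* Suppose $\Phi_S(\xi)=\Phi_{S'}(\xi')=x$, where $S=S'$ is allowed. Let $n$ be the largest index with $y_n(x)>0$. Then $\xi_k=\xi_k'$ for $k\le\min(n+1,d)$.

Let $Q$ be the face of the cube on which coordinate $n+1$ equals $0$ (if $n<d$), and coordinate $k$ equals $1$ whenever $k\le n$ and $\xi_k=1$. It contains $\xi$ and $\xi'$.

On $Q$, both maps involve only the barycentres $g_k$ with $y_k(x)>y_{k+1}(x)$. These are the vertices of the smallest simplex of the subdivision containing $x$, so they are common to $S$ and $S'$. Thus $\Phi_S=\Phi_{S'}$ on $Q$, and there neither map depends on the coordinates beyond $n+1$.

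The operator $I$ commutes with restriction to faces of the cube and preserves independence of a variable. So the two interpolated values agree, and $\mathcal Iv$ is well defined. It is continuous because the $\Phi_S$ are quotient maps.

If $x\in\Gamma_D$, then $\Phi_S(Q)\subset F_n\subset\Gamma_D$, since $F_n$ is the smallest face containing $x$. Hence $\mathcal Iv(x)=0$. ∎

### 5.3 Cutting off in codimension three

Solutions of systems may be unbounded near faces of codimension at least three, so we cut off there. Let $L\ge2$ be a power of two. Let $\phi$ equal $1$ on $[0,\frac12]$, equal $0$ on $[1,\infty]$, and be affine in between. Put
$$\chi_L=\prod_{k\le d-2}\phi(t_k/L),\qquad u^L=\chi_Lu .$$
For $d=2$ this means $u^L=u$.

The function $\chi_L$ is Lipschitz on $\overline\Omega$ and supported in $\{y_{d-2}\ge e^{-(d-2)L}\}$. As a function of $\xi$, it has Lipschitz constant at most $Ce^L$. By Lemma 6(a), $u^L\in V\cap C(\overline\Omega)$ and
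$$\|\widehat{u^L}\|_{C^\alpha([0,1]^d)}\le Ce^{M_1L}.\tag{8}$$

Let $d\ge3$. By (7), $|\nabla\chi_L|\le C/y_{d-2}$. On $S$ we have $\operatorname{dist}(x,F_{d-3})\le Cy_{d-2}$. Since $q<3$, Hardy's inequality and (F1) bound $|Du|+|u|/y_{d-2}$ in $L^q$.

The function $1-\chi_L$ is supported in $\{y_{d-2}\le e^{-L/2}\}$, a set of measure at most $Ce^{-L/2}$. Since $q>2$, Hölder's inequality gives
$$\|u-u^L\|_{H^1}\le Ce^{-cL}.\tag{9}$$

### 5.4 The error estimate

Let $R=2^J\ge2L$ and $U=\widehat{u^L}$. We bound $(1-I_k)U$ on a line in direction $k$.

First replace each other coordinate $\xi_j$ by $\max(\xi_j,e^{-R})$. By (8), this changes $(1-I_k)U$ by at most $Cp\,e^{M_1L-\alpha R}$. On the new line there are three cases.

* **$k<d$ and $t_k\ge R/2$.** By (8), the error is at most $Ce^{M_1L-\alpha R/2}$.
* **$k<d$ and $t_k\le R/2$.** Let $\Delta$ be the mesh interval containing $t_k$. The cutoff is affine on $\Delta$, and $1+s\ge|\Delta|$ for $s\in\Delta$. By Theorem 2, $U|_\Delta$ extends holomorphically to the $\kappa|\Delta|$-neighbourhood of $\Delta$, with bound $Ce^{M_2R}$. The Bernstein ellipse estimate for Chebyshev interpolation bounds the error by $Ce^{M_2R-\beta p}$, with a fixed $\beta>0$.
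* **$k=d$.** Lemma 6(b) gives the same bound $Ce^{M_2R-\beta p}$, after adjusting $M_2$ and $\beta$.

Fix an integer $n_0\ge(M_2+1)/\beta$ and use degree $n_0R$. Let $v_J=\mathcal Iu^L\in X_{J,n_0R}$. The identity $1-I=\sum_kI_1\cdots I_{k-1}(1-I_k)$ gives
$$\|u^L-v_J\|_\infty\le CR^de^{M_1L-\alpha R/2}.$$
The spaces are nested, so Lemma 7 applies to $v_{J+1}-v_J$:
$$\|v_{J+1}-v_J\|_{H^1}\le CR^{2d+2}e^{M_1L-\alpha R/2}.$$
For fixed $L$, the sequence $v_J$ is therefore Cauchy in $H^1$ and converges uniformly to $u^L$. Summing the tail gives
$$\|u^L-v_J\|_{H^1}\le Ce^{M_1L-\alpha R/4}.\tag{10}$$

Given a large $p$, let $R=2^J$ be maximal with $n_0R\le p$. Then $v_J\in V_p$. Choose $L=2^{-i}R$, where $i\ge1$ is fixed with $2^{-i}M_1\le\alpha/8$. Now (9) and (10) give $\|u-v_J\|_{H^1}\le Ce^{-cp}$.

Céa's lemma and (1) complete the proof. Small $p$ are absorbed in $C$. ∎

## 6. Proof of Theorem 3

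**(a)** Fix a $d$-simplex $T$. Let $Y\subset V$ consist of the polynomials of degree at most $n$ multiplied by the product of the barycentric coordinates of $T$, extended by zero. Each $u\in Y$ solves the problem with $f=A\,Du$.

By the standard growth bound for polynomials, $|f|\le C^{n+1}\|u\|_{H^1}$ on the complex $r_0$-neighbourhood of $T$. So all $u\in Y$ of norm $C^{-n-1}$ are admissible solutions. For some $n\le CN^{1/d}$ we have $\dim Y>N$, and then one of these solutions is $H^1$-orthogonal to $X$.

**(b)** Let $L$ be a large integer and $\Lambda$ a large constant. Suppose $X$ approximates every admissible solution with constant $A$ to within $e^{-\Lambda L}$. We show that $N\ge cL^2\log L$. Choosing $L\approx C(N/\log N)^{1/2}$ then proves (b).

*A family of solutions.* For $\lambda\in[2,L]$, choose $\omega\in[\pi/4,3\pi/4]$ with $\lambda\omega\in\pi\mathbb Z$. For $\mu\in[1,2]$ put
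$$u_{\lambda,\mu}=\operatorname{Im}(x+\mu e^{i\omega}y)^\lambda .$$
This function vanishes on both legs and solves the uniformly elliptic equation
$$\mu^2u_{xx}-2\mu\cos\omega\,u_{xy}+u_{yy}=0.$$
Its conormal derivative on the hypotenuse is a function $g(x)$, holomorphic and bounded by $C^L$ in a fixed neighbourhood of $[0,1]$. The corresponding load is $\mathcal F(v)=\sqrt2\int_\Omega\operatorname{div}\bigl(g(x)\,v\,(x,y)\bigr)$. Hence $C^{-L}u_{\lambda,\mu}$ is an admissible solution.

*Extracting monomials.* Put $\theta=y/x$ and $\Omega'=\{0<x<\frac12,\ 0<\theta<\frac18\}$. Let $\Pi$ be the orthogonal projection of $L^2(\Omega')$ onto the orthogonal complement of $X|_{\Omega'}$. On $\Omega'$,
$$u_{\lambda,\mu}=\sum_n\binom\lambda n\sin(n\omega)\,\mu^n\,x^\lambda\theta^n .$$
This series is holomorphic in $|\mu|<4$ and bounded there by $2^L$. For $\mu\in[1,2]$ we have $\|\Pi u_{\lambda,\mu}\|\le C^Le^{-\Lambda L}$. The two-constants theorem, followed by Cauchy's estimates on $|\mu|=\frac12$, gives
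$$\Bigl|\binom\lambda n\sin n\omega\Bigr|\;\|\Pi(x^\lambda\theta^n)\|\le C^Le^{-c\Lambda L}\qquad(1\le n\le L).$$

For $1\le j\le\frac12L\log L$, let $\lambda_j$ be a point of $(\mathbb Z+\frac12)/L$ nearest to $2e^{j/L}$. Then $\operatorname{dist}(\lambda_j,\mathbb Z)\ge1/(2L)$. Splitting the factors $\lambda_j-i$ by sign gives
$$\Bigl|\binom{\lambda_j}n\Bigr|\ge(2Ln)^{-2}2^{-n}\ge C^{-L}.$$
Of any two consecutive $n$, at least one has $|\sin n\omega|\ge\sin(\pi/8)$. So at least $cL^2\log L$ pairs $(j,n)$ satisfy
$$\|\Pi(x^{\lambda_j}\theta^n)\|\le C^Le^{-c\Lambda L}.\tag{11}$$

*Independence.* We have $(\lambda_{j+1}+1)/(\lambda_j+1)\ge e^{c/L}$. By Müntz's distance formula in $L^2((0,1),x\,dx)$, the distance from $x^{\lambda_j}$ to the span of the other $x^{\lambda_i}$ is
$$\frac1{\sqrt{2\lambda_j+2}}\prod_{i\ne j}\frac{|\lambda_i-\lambda_j|}{\lambda_i+\lambda_j+2}\ge\frac cL\prod_{i\ge1}\tanh^2\frac{ci}{L}\ge C^{-L}.$$
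Rescaling to $(0,\frac12)$ costs another factor $C^{-L}$. Likewise, the coefficients of a polynomial of degree $L$ are at most $C^L$ times its $L^2(0,\frac18)$ norm. Since $dx\,dy=x\,dx\,d\theta$,
$$\Bigl\|\sum c_{jn}x^{\lambda_j}\theta^n\Bigr\|_{L^2(\Omega')}\ge C^{-L}\max|c_{jn}|.$$

For $\Lambda$ large, every nonzero $w$ in the span of the functions in (11) therefore satisfies $\|\Pi w\|<\|w\|$. No such $w$ is orthogonal to $X|_{\Omega'}$. Hence $N\ge cL^2\log L$. ∎

## 7. Proof of Theorem 4

The *logarithmic length* of $[s_1,s_2]\subset(0,\infty)$ is $\log(s_2/s_1)$.

**Lemma 9.** Let $0<|\sigma|<1$, $\gamma>1$ and $\Lambda>0$. Suppose a polynomial $P$ of degree less than $n$ satisfies $|P(s)s^{-\sigma}-1|\le e^{-\Lambda}$ on an interval of logarithmic length $\ell$. Then $\ell\le C_{\sigma,\gamma}(n/\Lambda)^\gamma$.

*Proof.* Put $h=\ell/n$ and $(\mathcal Sg)(s)=g(e^hs)$. The operator $\prod_{j=0}^{n-1}(\mathcal S-e^{jh})$ annihilates $P$. Apply it to $P=s^\sigma+(P-s^\sigma)$ at the left endpoint. This gives
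$$\prod_j|e^{\sigma h}-e^{jh}|\le e^{-\Lambda}\prod_j(e^{\sigma h}+e^{jh}).$$
Since $\log\coth x\le C_\gamma x^{-1/\gamma}$ and $|j-\sigma|\ge c(j+1)$,
$$\Lambda\le\sum_{j=0}^{n-1}\log\coth\frac{|j-\sigma|h}2\le C\sum_{j=1}^n(jh)^{-1/\gamma}\le Cn\,\ell^{-1/\gamma}.\qquad∎$$

**Lemma 10.** Let $Q\subset(0,\infty)^2$ be compact and convex. Suppose that all its horizontal chords, vertical chords, and chords on rays from $0$ have logarithmic length at most $\ell$. Then
$$\int_Q\frac{dx\,dz}{xz}\le C(\ell+\ell^2).$$

*Proof.* Take the midpoint of a point of $Q$ with maximal $x$ and one with maximal $z$. Rescale the axes so that this midpoint is $(1,1)$. Then $Q\subset(0,2]^2$.

By the bound on radial chords, the part $\frac14\le z/x\le4$ contributes at most $\ell\log16$.

Let $(x,z)\in Q$ with $z<x/4$. The segment $(1-s)(x,z)+s(1,1)$ meets the ray of slope $\frac14$ at some $s\le x/3\le\frac23$. The meeting point lies in $Q$ and has abscissa in $[x/3,4x/3]$. So on this part of $Q$, $\log x$ ranges over an interval of length at most $\ell+\log4$. By the bound on vertical chords, this part contributes at most $\ell(\ell+\log4)$.

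The part $z>4x$ is symmetric. ∎

*Proof of Theorem 4.* We treat $d=3$ first. Let $L$ be large, and assume $\|u-v\|_{L^2}\le e^{-30L}$ and $N\le L^5$. It suffices to prove $N\ge cL^5$, since the choice $L=CN^{1/5}$ with $C$ large then gives a contradiction.

**Step 1: the leading singularity.** Rotate about the $z$-axis so that the positive $x$-direction bisects the interior angle $3\pi/2$ at the re-entrant edge $\{x=y=0,\ z>0\}$.

Let $\varphi>0$ be the first Dirichlet eigenfunction of the spherical cross-section of $\Omega$ at $0$, with eigenvalue $\lambda(\lambda+1)$. This cross-section contains the lune of angle $3\pi/2$ and has larger area, so $0<\lambda<\frac23$. The standard vertex and edge expansions [7] give, for some $\epsilon\in(0,1)$,
$$u=c'r^\lambda\varphi+O(r^{\lambda+\epsilon}),\qquad\varphi=c''\psi^{2/3}\cos(2\vartheta/3)+O(\psi^{2/3+\epsilon}).$$
Here $r$, $\psi$ and $\vartheta$ are the radius, polar angle and azimuth.

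Both coefficients are positive. The spherical integral of $u\varphi$ is positive and, by separation of variables, has the form $c'\|\varphi\|^2r^\lambda-Cr^2$ with $C>0$. So $c'>0$. The first azimuthal Fourier coefficient of $\varphi$ is a positive bounded solution of Legendre's equation of order $\frac23$. So $c''>0$.

Consider the convex polytope
$$\mathcal R=\{e^{-2L}\le z\le e^{-L},\ \ e^{-\epsilon L}\le x/z\le e^{-\epsilon L/2},\ \ |y|\le x\}.$$
On $\mathcal R$ the expansions give
$$u=u_0\,(1+O(e^{-cL})),\qquad u_0=c'c''z^{\lambda-2/3}\operatorname{Re}(x+iy)^{2/3}\ge ce^{-2L}.\tag{12}$$
Interior estimates give $|\nabla u|\le Ce^{3L}$ there. The measure $d\nu=dx\,dy\,dz/(x^2z)$ has density at most $e^{8L}$ on $\mathcal R$, and $\nu(\mathcal R)=\epsilon L^2$.

**Step 2: uniform errors.** Put $K'=\overline K\cap\mathcal R$. The cells with $|K'|<e^{-9L}$ have total $\nu$-measure at most $L^5e^{-L}\le1$. We discard them.

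Each remaining $K'$ is convex, with inradius at least $ce^{-9L}$. Let $H=\max_{K'}|u-v|$, where $v$ denotes the polynomial on $K$. Markov's inequality and $p_K\le L^5$ give $|\nabla(u-v)|\le e^{10L}(H+1)$ on $K'$.

Suppose $H\ge e^{-3L}$. Shrink $K'$ by the factor $ce^{-13L}$ about a maximum point. On the resulting set, $|u-v|\ge H/2$. Hence $\|u-v\|_{L^2}^2\ge ce^{-6L}e^{-39L}e^{-9L}$, contrary to our assumption. So $H<e^{-3L}$, and (12) gives
$$|v/u_0-1|\le e^{-cL}\quad\text{on }K'.\tag{13}$$

**Step 3: counting.** On each plane $y=\theta x$ with $|\theta|\le1$, the function $u_0$ is a multiple of $x^{2/3}z^{\lambda-2/3}$. Along horizontal, vertical and radial chords it is a pure power, with exponent $\frac23$, $\lambda-\frac23$ and $\lambda$ respectively. All three exponents lie in $(-1,1)\setminus\{0\}$.

Apply Lemma 9 to (13) with $\gamma=3$ and with $\gamma=\frac32$. The logarithmic length $\ell$ of any such chord of $K'$ satisfies
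$$\ell+\ell^2\le C(p_K+1)^3/L^3.$$
Since $d\nu=d\theta\,dx\,dz/(xz)$, Lemma 10 yields $\nu(K')\le C(p_K+1)^3/L^3$. Summing over the cells gives $\epsilon L^2-1\le CN/L^3$. Thus $N\ge cL^5$.

**The case $d=2$.** Use
$$\mathcal R=\{e^{-2L}\le x\le e^{-L},\ |y|\le x\},\qquad u_0=c'\operatorname{Re}(x+iy)^{2/3},\qquad d\nu=dx\,dy/x^2 .$$
Then $\nu(\mathcal R)=2L$, and (13) follows as before. Lemma 9 with $\gamma=2$, applied on rays from $0$, gives $\nu(K')\le C(p_K+1)^2/L^2$. Summing gives $N\ge cL^3$. ∎
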